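\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}

\title{Simultaneously Convergent Frequencies of Words\\ in Independent Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
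\noindent We study numbers whose expansions in countably many real bases have prescribed statistics. F\"arm proved that if only accumulation points of the frequencies of words are prescribed, then the Hausdorff dimension of the intersection is the infimum of the dimensions. Here the frequencies are required to converge. For pairwise multiplicatively independent bases, we show that the numbers which are generic for a given invariant measure in each base form a set of dimension at least one minus the sum of the codimensions of the measures. For ergodic measures the dimension equals the positive part of this number. A single formula covers limits in some bases and accumulation points in others. The method also gives integers with almost all digits restricted in several bases, under the condition predicted by the probabilistic heuristic. In particular, the part of $\binom{2n}{n}$ composed of the primes $3$, $5$ and $7$ is $n^{o(1)}$ along an infinite sequence.
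\end{abstract}

\section{Introduction}

\subsection{Frequencies in independent bases}

Let $\beta>1$ and let $f_\beta(x)=\beta x \bmod 1$ on $[0,1)$. The digits of $x$ in base $\beta$ form the sequence $a(x,\beta)=(\lfloor \beta f_\beta^n(x)\rfloor)_{n\geq0}$. The closure $S_\beta$ of the set of these sequences is the $\beta$-shift of R\'enyi \cite{Renyi} and Parry \cite{Parry}. Integer bases are allowed and give full shifts. Write $\sigma$ for the shift and $\cM_\beta$ for the set of $\sigma$-invariant probability measures on $S_\beta$. For $\mu\in\cM_\beta$ with entropy $h(\mu)$, put
\[
\codim\mu=1-\frac{h(\mu)}{\log\beta}\in[0,1].
\]
For $a\in S_\beta$ let $E_n(a)=\frac1n\sum_{k<n}\delta_{\sigma^ka}$. Let $A^\beta(x)\subset\cM_\beta$ be the set of weak accumulation points of $E_n(a(x,\beta))$, and let
\[
G^\beta_\mu=\{\,x\in[0,1): A^\beta(x)=\{\mu\}\,\}.
\]
Thus $x\in G_\mu^\beta$ means that every word $w$ has limiting frequency $\mu[w]$ in the expansion of $x$.

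One may also look only at the words of one length $m$. Let $A^{\beta,m}(x)$ be the set of accumulation points of the vector of their frequencies, and let $G^{\beta,m}_{\bar p}$ be the set of $x$ for which this vector converges to $\bar p$. By a \emph{frequency vector} we mean a vector $\bar p=(\mu[w])_{|w|=m}$ with $\mu\in\cM_\beta$. No other vectors occur as accumulation points. Let $\codim\bar p$ be the least value of $\codim\mu$ among the measures giving $\bar p$. For a single base it is well known that
\begin{equation}\label{onebase}
\dim_H G^{\beta,m}_{\bar p}=\dim_H\{\,x:\bar p\in A^{\beta,m}(x)\,\}=1-\codim\bar p,
\end{equation}
compare \cite{PS2}. This also follows from the proofs below.

F\"arm \cite{Farm} proved that a countable intersection of sets of the second kind in \eqref{onebase}, taken in different expansions, has dimension equal to the infimum of the dimensions. He treated full-branch expanding maps with bounded distortion, and the bases $\beta\in(1,2)$ for which the expansion of $1$ terminates. F\"arm and Persson carried the method over to fractals \cite{FP1} and to all $\beta>1$ \cite{FP2}. The method rests on large intersection classes, whose members are dense $G_\delta$ sets. It therefore says nothing about the sets $G^{\beta,m}_{\bar p}$ and $G^\beta_\mu$, which are meagre. Accumulation points in different bases can be arranged at different scales, whereas limits have to be arranged at all scales at once.

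For limits, two kinds of results are available. The theorems of Host \cite{Host} and of Hochman and Shmerkin \cite{HS} give points which are generic for an ergodic measure of positive entropy in one base and normal in independent integer or Pisot bases. There, all the measures but one have maximal entropy. In the other direction, Shmerkin \cite{Sh2} and Wu \cite{Wu} proved Furstenberg's conjectured upper bound for the intersection of two closed invariant sets. Austin \cite{Austin} found a short proof, and Corso and Shmerkin \cite{CS} extended the bound to any finite number of pairwise independent integer bases. We know of no earlier result giving the dimension of $G^2_\mu\cap G^3_\nu$ for a pair of non-uniform Bernoulli measures whose codimensions sum to less than $1$.

Let $\cI$ and $\cJ$ be countable, possibly finite or empty, index sets. We consider real bases $\beta_i>1$, $i\in\cI$, and $\alpha_j>1$, $j\in\cJ$, subject to one condition.
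\begin{enumerate}
\item[$(*)$] The numbers $\log\beta_i/\log\beta_{i'}$ and $\log\beta_i/\log\alpha_j$ are irrational for all distinct $i,i'\in\cI$ and for all $i\in\cI$, $j\in\cJ$, respectively.
\end{enumerate}
No relation between the $\alpha_j$ is excluded, and they may be repeated. We give the empty set dimension $0$. If $\cJ$ is empty, the supremum below is $0$ and the infimum is $1$.

\begin{thm}\label{main}
Assume $(*)$ and let $\mu_i\in\cM_{\beta_i}$ and $\nu_j\in\cM_{\alpha_j}$. Put
\[
X=\bigcap_{i\in\cI}G^{\beta_i}_{\mu_i}\cap\bigcap_{j\in\cJ}\{\,x:\nu_j\in A^{\alpha_j}(x)\,\},
\qquad
\Delta=1-\sum_{i\in\cI}\codim\mu_i-\sup_{j\in\cJ}\codim\nu_j .
\]
Then $\dim_HX\geq\Delta$. If all the measures are ergodic, then
\[
\dim_HX=\max\{\Delta,0\}.
\]
\end{thm}

The main point is the lower bound. The upper bound is an analogue, for generic points and real bases, of the results of \cite{Sh2,Wu,CS}.

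For a frequency vector $\bar p$ of words of length $m$ in an integer base $b$, and a word $w=w_1\dots w_m$ with $p_w>0$, put
\[
p(w)=\frac{p_w}{\sum_{a}p_{w_1\dots w_{m-1}a}},\qquad
\codim_\infty\bar p=\max_{w:\,p_w>0}\log_b\big(b\,p(w)\big).
\]

\begin{thm}\label{vectors}
Assume $(*)$ and let $\bar p_i$ and $\bar q_j$ be frequency vectors, for words of length $m_i$ in base $\beta_i$ and of length $k_j$ in base $\alpha_j$. Then
\begin{multline*}
\dim_H\Big(\bigcap_{i\in\cI}G^{\beta_i,m_i}_{\bar p_i}\cap\bigcap_{j\in\cJ}\{\,x:\bar q_j\in A^{\alpha_j,k_j}(x)\,\}\Big)\\
\geq\inf_{j\in\cJ}\dim_H\{\,x:\bar q_j\in A^{\alpha_j,k_j}(x)\,\}-\sum_{i\in\cI}\big(1-\dim_HG^{\beta_i,m_i}_{\bar p_i}\big).
\end{multline*}
Equality holds if $\cI$ is empty. It also holds if all the bases are integers and $\sum_i\codim_\infty\bar p_i+\sup_j\codim_\infty\bar q_j\leq1$.
\end{thm}

The case $\cI=\emptyset$ is F\"arm's intersection theorem for $\beta$-shifts, with arbitrary bases. As an example with limits, the numbers whose binary digits have frequencies $(\frac13,\frac23)$ and whose ternary digits have frequencies $(\frac12,\frac14,\frac14)$ form a set of dimension
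\[
\Big(\log_23-\frac23\Big)+\frac32\log_32-1=0.8646\ldots.
\]
If the two vectors are only required to be accumulation points, the dimension is $\log_23-\frac23=0.9182\ldots$.

The theorems on non-convergent frequencies in \cite{Farm,FP2} extend in the same way.

\begin{thm}\label{nonconv}
Assume $(*)$ and let $\mu_i\in\cM_{\beta_i}$ be ergodic. Consider the points of $\bigcap_{i\in\cI}G^{\beta_i}_{\mu_i}$ for which, for every $j\in\cJ$, no word of $S_{\alpha_j}$ has a limiting frequency in base $\alpha_j$. They form a set of Hausdorff dimension $\max\{1-\sum_i\codim\mu_i,0\}$.
\end{thm}

We do not know whether the lower bounds are sharp in the cases where equality is not claimed. The nonlinear maps of \cite{Farm} are not treated here.

\subsection{Digits of integers}

Enumerate the words of $S_\beta$ as $w^1,w^2,\dots$ and put $\|\mu-\nu\|=\sum_k2^{-k}|\mu[w^k]-\nu[w^k]|$. This metrises weak convergence.

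\begin{deff}
A word $w$ of $S_\beta$ of length $n$ is $\epsilon$-typical for $\mu$ if $\|E_n(w0^\infty)-\mu\|<\epsilon$.
\end{deff}

\begin{thm}\label{integers}
Let $b_1,\dots,b_d\geq2$ be pairwise multiplicatively independent integers, let $\mu_i\in\cM_{b_i}$, and let $0<\gamma<1-\sum_i\codim\mu_i$. For every $\epsilon>0$ and all large $N$, there are at least $N^\gamma$ integers in $[N,2N]$ whose string of digits in base $b_i$ is $\epsilon$-typical for $\mu_i$ for every $i$.
\end{thm}

\begin{cor}\label{graham}
Let $\epsilon>0$.
\begin{enumerate}
\item[(a)] Let the $b_i$ be as above and let $D_i\subset\{0,\dots,b_i-1\}$ be non-empty sets with $0<\gamma<1-\sum_i\log_{b_i}(b_i/\#D_i)$. For all large $N$, at least $N^\gamma$ integers $n\in[N,2N]$ have, for every $i$, all but at most $\epsilon\log n$ of their base $b_i$ digits in $D_i$.
\item[(b)] For all large $N$ there are at least $N^{0.025}$ integers $n\in[N,2N]$ such that $\binom{2n}{n}=n_1n_2$ with $\gcd(n_1,105)=1$ and $n_2\leq n^\epsilon$.
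\end{enumerate}
\end{cor}

Bloom and Croot \cite{BC}, improving on Croot, Mousavi and Schmidt \cite{CMS}, found infinitely many integers as in (a) for the sets $D_i=\{a:a<\kappa_ib_i\}$, under the condition $\sum_i\log_{b_i}(320d^5/\kappa_i)<1/(2d)$. For $d=3$ and $\kappa_i=\frac12$ this covers bases above $10^{94}$. The condition $\sum_i\log_{b_i}(b_i/\#D_i)<1$ is the one in their Conjecture~1. That conjecture allows no exceptional digits at all, and neither does Graham's conjecture that $\binom{2n}{n}$ is coprime to $105$ infinitely often. We prove neither of them.

\section{Projections and Fourier transforms}

Expanding one number in $d$ bases amounts to magnifying the diagonal of $[0,1)^d$. At each scale one sees a line segment in the cube, and one wants it to pass near many points all of whose coordinates have typical digits. The idea of the proof is to show this first for almost every line, and then to deal with the exceptional lines by counting. On an exceptional line we choose the next block of digits arbitrarily, but from a short list. An entropy inequality of the kind that gives upper bounds in Furstenberg's problem then shows that this list can be used only rarely.

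The statement about almost every line rests on two known theorems. The first is due to Gan, Guo and Wang \cite[Theorem 1.1]{GGW}. For $d=2$ it is Marstrand's projection theorem.

\begin{thm}\label{ggw}
Let $g\colon[-1,1]\to\R^d$, $d\geq2$, be smooth, with $g'(s),\dots,g^{(d)}(s)$ linearly independent for every $s$. Let $1\leq k\leq d$ and let $F\subset[0,1]^d$ be a Borel set. For almost every $s$, the orthogonal projection of $F$ to the span of $g'(s),\dots,g^{(k)}(s)$ has Hausdorff dimension $\min\{\dim_HF,k\}$.
\end{thm}

The second is due to Kaufman and Tsujii \cite{Tsujii}. We use it only for homogeneous measures, for which see also \cite[Sections 1 and 2]{MS}.

\begin{thm}\label{kt}
Let $\rho$ be a self-similar measure on $\R$ which is not a point mass, and let $\epsilon>0$. There is a $\kappa>0$ such that, for all large $R$, the set $\{\xi\in[-R,R]:|\hat\rho(\xi)|\geq R^{-\kappa}\}$ can be covered by $R^\epsilon$ intervals of length $1$.
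\end{thm}

\section{Proofs}

We use the maximum norm on $\R^d$ and write $\one=(1,\dots,1)$. Products, powers and exponentials of vectors are taken coordinatewise. Shannon entropy and mutual information are denoted by $H$ and $I$.

\subsection{Cylinders and typical words}

Put $\pi_\beta(a)=\sum_{n\geq0}a_n\beta^{-n-1}$, both for sequences and for finite words. This map is at most two-to-one on $S_\beta$. For a word $w$ of $S_\beta$ of length $n$, the points whose expansion begins with $w$ form a half-open interval $C_w$ with left endpoint $\pi_\beta(w)$, called a cylinder of generation $n$. There are $O(\beta^n)$ such cylinders, and $f_\beta^n$ maps $C_w$ affinely onto $[0,\beta^n|C_w|)$. There is a measure in $\cM_\beta$ of codimension $0$ that gives positive mass to every word. For these facts see \cite{Renyi,Parry}.

We call $w$ and $C_w$ \emph{full} if $|C_w|=\beta^{-n}$. The word $0$ is full, and concatenations of full words are full. If $|C_w|\geq\beta^{-n-k}$, then $w0^k$ is full. In particular, $w0$ is full if $w$ can be followed by a non-zero digit. The next lemma is related to the results of Bugeaud and Wang \cite{BW} on the distribution of full cylinders.

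\begin{lem}\label{count}
An interval $J\subset[0,1)$ meets $O(|J|\beta^n+n+1)$ cylinders of generation $n$, where the constant depends only on $\beta$.
\end{lem}

\begin{proof}
An interval $[0,u]\subset[0,1)$ lies either in $C_{0^n}$, or in some $C_{0^k}$ with $k<n$ and $\beta^{-k}\leq\beta u$. So it meets $O(u\beta^n+1)$ cylinders of generation $n$. Applying $f_\beta^k$, we get the same bound for an initial segment of length $u$ of any cylinder of generation $k\leq n$. Let $a$ be the expansion of the left endpoint of $J$. Then $J$ is covered by $C_{a_0\dots a_{n-1}}$ and the $O(n)$ disjoint cylinders $C_{a_0\dots a_{k-1}b}$ with $k<n$ and $b>a_k$. It meets each of the latter in an initial segment or not at all. Summing gives the bound.
\end{proof}

\begin{rem}\label{concat}
Suppose that a word $w$ is cut into pieces, and that the pieces which are $\epsilon$-typical for $\mu$ and have length at least $n$ make up all but a proportion $\epsilon'$ of $w$. By convexity of the norm, $w$ is $(\epsilon+\epsilon'+o(1))$-typical for $\mu$ as $n\to\infty$. Likewise, changing, adding or removing a bounded number of digits of a word of length $n$ changes its empirical measure by $o(1)$.
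\end{rem}

The passage to full words in the following lemma is the one used by Pfister and Sullivan \cite{PS1}.

\begin{lem}\label{words}
Let $\mu\in\cM_\beta$ with $h(\mu)>0$ and let $\epsilon>0$. For arbitrarily large $m$ there are at least $e^{m(h(\mu)-\epsilon)}$ full words of length $m$ which are $\epsilon$-typical for $\mu$, begin with $0$ and are different from $0^m$.
\end{lem}

\begin{proof}
Let $\epsilon'>0$ be small and let $\nu$ be ergodic. The theorems of Birkhoff and Shannon--McMillan--Breiman give at least $e^{n(h(\nu)-\epsilon')}$ words of length $n$ which are $\epsilon'$-typical for $\nu$, for every large $n$. Replacing the last non-zero digit, if there is one, by $0$ makes a word full, and this operation is $O(n)$-to-one. By the ergodic decomposition, $\mu$ can be approximated, in norm and in entropy, by finite rational convex combinations of ergodic measures. Concatenate full words for these ergodic measures, with lengths proportional to the weights. Then put a $0$ in front and discard the word $0^m$. The claim follows from Remark \ref{concat}.
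\end{proof}

\subsection{An entropy inequality}\label{entropy}

Until the end of Section \ref{every} we fix bases $\beta_1,\dots,\beta_d$ such that the numbers $\ell_i=\log\beta_i$ have pairwise irrational ratios. We identify the torus $\T=\prod_i\R/\ell_i\Z$ with $\prod_i[0,\ell_i)$. Let $\Gamma\subset\T$ be the closure of the image of $\R\one$, equipped with its Haar probability measure. The annihilator of $\Gamma$ is
\[
\Lambda=\Big\{\,k\in\Z^d:\sum_ik_i/\ell_i=0\,\Big\}.
\]

The vectors $c$ for which $\R c$ projects into $\Gamma$ form the subspace given by $\sum_ik_ic_i/\ell_i=0$, $k\in\Lambda$. Suppose that this subspace lies in a hyperplane $\{c_i=c_j\}$. Then the real span of $\Lambda$, and hence $\Lambda$ itself, contains a non-zero vector supported on $\{i,j\}$, which is impossible since $\ell_i/\ell_j$ is irrational. We may therefore fix such a vector $c$ with distinct coordinates. Then $\one,c,\dots,c^{d-1}$ is a basis of $\R^d$, and we write
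\[
y=\sum_{k=1}^dy^{(k)}c^{k-1},\qquad \Pi_ky=(y^{(k+1)},\dots,y^{(d)}).
\]

Call $\tau>0$ \emph{admissible} if $1/\tau$ is not a rational linear combination of the $1/\ell_i$. A measure on $\T$ which is invariant under translation by $\tau\one$ then has its Fourier coefficients supported on $\Lambda$. So it is invariant under $\Gamma$, and each of its coordinates is uniformly distributed. In this section and the next, $\tau$ is any admissible number.

We use a version of Furstenberg's magnification dynamics \cite{Furstenberg}. Let $\Omega$ be the product over $i$ of the suspensions of $(S_{\beta_i},\sigma)$ with constant roof $\ell_i$. It is a compact metrisable space with points $\omega=(a,\theta)$, where $a=(a_i)\in\prod_iS_{\beta_i}$ and $\theta\in\prod_i[0,\ell_i)$. It carries the continuous semiflow
\[
\Phi_t(a,\theta)=\big((\sigma^{n_i}a_i)_i,\ (\theta_i+t-n_i\ell_i)_i\big),\qquad n_i=n_i(t,\theta)=\lfloor(\theta_i+t)/\ell_i\rfloor .
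\]
Let $W_t(\omega)$ be the $d$-tuple of words formed by the first $n_i(t,\theta)$ digits of $a_i$. Put
\[
Y(\omega)=\big(e^{\theta_i}\pi_{\beta_i}(a_i)\big)_i,\qquad Z=\Pi_1Y .
\]
Thus $Z$ specifies the line through $Y$ in the direction $\one$. The function $Y$ is bounded, and
\begin{equation}\label{scaling}
Y-e^{-t}\,Y\circ\Phi_t\quad\text{is a function of }(\theta,W_t).
\end{equation}

For a probability measure $\eta$ on $\Omega$ put $F_t(\eta)=H_\eta(W_t\mid\theta,Z)$. This is a concave function of $\eta$, and it is $O(t+1)$. By \eqref{scaling}, the triple $(\theta,Z,W_t)$ determines $(\theta,Z)\circ\Phi_t$. Hence
\begin{equation}\label{chain}
F_{t+u}(\eta)\leq F_t(\eta)+F_u(\Phi_t\eta).
\end{equation}
We call a probability measure $\lambda$ \emph{invariant} if $\Phi_\tau\lambda=\lambda$. Then $F_t(\lambda)$ and $H_t=H_\lambda(W_t\mid\theta)$ are subadditive in $t\in\tau\N$, and along these $t$ we define
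\[
h(\lambda)=\lim\frac{H_t}t=\inf\frac{H_t}t,\qquad \phi(\lambda)=\lim\frac{F_t(\lambda)}t=\inf\frac{F_t(\lambda)}t .
\]
The functions $\theta$, $a$, $Y$ and $W_t$ are continuous except where some $\theta_i$ or $\theta_i+t$ lies in $\ell_i\Z$. So they are continuous almost everywhere for each invariant measure.

\begin{lem}\label{limit}
The function $\phi$ is affine and upper semicontinuous on the invariant measures. If $\eta_k$ are probability measures on $\Omega$, $N_k\to\infty$ and $\lambda_k=N_k^{-1}\sum_{j<N_k}\Phi_{j\tau}\eta_k$ converges weakly to $\lambda$, then $\lambda$ is invariant and
\[
\phi(\lambda)\geq\limsup_{k\to\infty}\frac{F_{N_k\tau}(\eta_k)}{N_k\tau}.
\]
\end{lem}

\begin{proof}
The number $F_t(\eta)$ is the infimum of $\int-\log q(W_t\mid\theta,Z)\,d\eta$ over the continuous, strictly positive probability kernels $q$ from $\R^{2d-1}$ to the finite set of values of $W_t$. So $F_t$ is upper semicontinuous at every invariant measure, and hence $\phi$ is upper semicontinuous. It is affine because, for a mixture of two measures, $F_t$ differs from the corresponding average by at most $\log2$.

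The invariance of $\lambda$ is clear. Let $u=m\tau$. By \eqref{chain}, for each residue $j_0$ modulo $m$,
\[
F_{N_k\tau}(\eta_k)\leq\sum_{j<N_k,\ j\equiv j_0}F_u(\Phi_{j\tau}\eta_k)+O(u).
\]
Averaging over $j_0$ and using concavity gives $F_{N_k\tau}(\eta_k)\leq\frac{N_k}mF_u(\lambda_k)+O(u)$. Divide by $N_k\tau$, let $k\to\infty$, and then let $m\to\infty$.
\end{proof}

Call $\lambda$ \emph{diffuse} if the conditional law of $Y$ given $(\theta,Z)$ is almost surely non-atomic. Equivalently, every graph $\{Y=g(\theta,Z)\}$ with $g$ Borel is a null set.

\begin{lem}\label{diffuse}
If $\lambda$ is invariant and ergodic for the semiflow and $\phi(\lambda)>0$, then $\lambda$ is diffuse.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the set where $Y$ is an atom of its conditional law. Up to null sets, $\mathcal A$ is a countable union of graphs and contains every graph. On a set where $W_t$ is constant, \eqref{scaling} shows that $(\theta,Z)\circ\Phi_t$ determines $(\theta,Z)$, and that $(\theta,Y)$ determines $Y\circ\Phi_t$. So $\Phi_t$ maps a graph into finitely many graphs, and $\mathcal A\subset\Phi_t^{-1}\mathcal A$ up to a null set. By ergodicity $\lambda(\mathcal A)$ is $0$ or $1$.

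In the second case the conditional law of $a$ given $(\theta,Z)$ is purely atomic. Under such a law, a variable with $e^{O(t)}$ values has entropy $o(t)$. Dominated convergence then gives $F_t(\lambda)=o(t)$, contrary to the assumption.
\end{proof}

The proof of the next proposition starts from Austin's observation \cite{Austin} that two points on a line determine its direction. As in \cite{Wu,Austin}, it uses that the direction evolves with zero entropy. To handle $d\geq3$ with only pairwise independence, we apply the observation successively to the projections $\Pi_1,\dots,\Pi_{d-1}$.

\begin{prop}\label{key}
If $\lambda$ is invariant and diffuse, then $h(\lambda)\geq d-1+\phi(\lambda)$.
\end{prop}

\begin{proof}
For $d=1$ this is trivial, so let $d\geq2$. The times $t,u$ lie in $\tau\N$. For a vector $y$, let $[y]_t$ be the dyadic cube of side $2^{-\lfloor t/\log2\rfloor}$ that contains $y$. We shall often use that if the conditioning determines $y$ up to $O(e^{-t})$, then $[y]_t$ has conditional entropy $O(1)$. Put
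\[
Q_k(t)=H([\Pi_kY]_t\mid\theta),\qquad 1\leq k\leq d,
\]
so that $Q_d=0$.

\medskip\noindent\emph{Step 1: entropy rates.} We first note that
\begin{equation}\label{pinsker}
I(\theta;W_t)=o(t).
\end{equation}
Indeed, let $\mathcal Q$ be a finite partition depending only on $\theta$. Then
\[
H(W_{nu})\leq H\Big(\bigvee_{j<n}\Phi_{ju}^{-1}\mathcal Q\Big)+nH(W_u\mid\mathcal Q).
\]
The first term on the right is $o(n)$, since a translation of a torus has zero entropy. Refining $\mathcal Q$ we get $\limsup H(W_t)/t\leq H_u/u$. Letting $u\to\infty$ gives \eqref{pinsker}.

Since $\theta$ and $\theta\circ\Phi_t$ determine each other, we have
\[
I(W_u\circ\Phi_t;W_t\mid\theta)=H_t+H_u-H_{t+u}.
\]
Also, $(\theta,W_u)$ determines $Y$ up to $O(e^{-u})$. Hence, by \eqref{scaling},
\begin{align}
H([\Pi_kY]_{t+u}\mid\theta,W_t)&=H([\Pi_kY]_u\circ\Phi_t\mid\theta,W_t)+O(1)\notag\\
&\geq Q_k(u)-(H_t+H_u-H_{t+u})-O(1).\label{tail}
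\end{align}
The left side is at most $Q_k(t+u)-Q_k(t)+O(1)$. So $H_t-Q_k(t)$ is subadditive up to a bounded error, and the limit $D_k=\lim Q_k(t)/t$ exists. Moreover,
\[
H_t-Q_1(t)\geq H(W_t\mid\theta,[Z]_t)-O(1)\geq F_t(\lambda)-O(1).
\]
Thus $h(\lambda)\geq D_1+\phi(\lambda)$, and it suffices to prove that $D_k\geq1+D_{k+1}$ for $1\leq k\leq d-1$.

\medskip\noindent\emph{Step 2: two points in a slab.} Fix such a $k$. If $k\geq2$, assume by induction that $D_{k-1}\geq1+D_k$. Put $\delta=e^{-t}$ and $U=[\Pi_kY]_{2t}$. Let $\omega$ and $\tilde\omega$ each have law $\lambda$, have the same value of $(\theta,U)$, and be conditionally independent given this value. A tilde denotes evaluation at $\tilde\omega$. Put
\[
V=Y-\tilde Y,\qquad \rho=\big\lfloor\min\{t,\log^+(1/|V^{(k)}|)\}\big\rfloor .
\]
Note that $H(\rho)\leq\log(t+1)$. We claim that
\begin{equation}\label{apart}
\E\rho=o(t).
\end{equation}

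Let $k=1$. The probability that $|V^{(1)}|\leq2^{-n}$ is at most
\[
3\,\E\sum_J\lambda(Y^{(1)}\in J\mid\theta,U)^2,
\]
where $J$ runs over the dyadic intervals of length $2^{-n}$. By martingale convergence this tends, as $t\to\infty$, to the same expression with $Z$ in place of $U$. That expression tends to $0$ as $n\to\infty$, because $\lambda$ is diffuse. So $\rho/t\to0$ in probability, which gives \eqref{apart}.

Let $k\geq2$. By conditional independence and the induction hypothesis,
\[
H([\tilde Y^{(k)}]_{2t}\mid\omega)=Q_{k-1}(2t)-Q_k(2t)\geq2t-o(t).
\]
Given $\omega$ and $\rho$, the variable $[\tilde Y^{(k)}]_{2t}$ takes $O(e^{2t-\rho})$ values. So the left side is at most $2t-\E\rho+o(t)$, and \eqref{apart} follows.

\medskip\noindent\emph{Step 3: perturbing the direction.} Let $s$ be uniform on $[0,\delta]$ and independent of $(\omega,\tilde\omega)$. Put $\theta'=\theta+sc\in\R^d$ and $Y'=e^{sc}Y$, so that $Y'$ is a function of $(a,\theta')$. Conditioning on $(\theta',s)$ is the same as conditioning on $(\theta,s)$. Define
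\[
A=\big([Y'^{(k)}]_t,\ [\Pi_kY']_{2t}\big),\qquad B=\big([Y'^{(k+1)}]_t,\ [\Pi_{k+1}Y']_{2t}\big),
\]
and define $\tilde A$ and $\tilde B$ from $\tilde\omega$ with the same $s$. Note that $B$ is a function of $A$.

We have $\Pi_kV=O(\delta^2)$ and $V':=Y'-\tilde Y'=V+scV+O(\delta^2)$. Multiplication by $c$ sends each of the first $k$ basis vectors to the next one. Therefore
\begin{equation}\label{shear}
V'^{(k)}=V^{(k)}+O(\delta),\quad V'^{(k+1)}=sV^{(k)}+O(\delta^2),\quad \Pi_{k+1}V'=O(\delta^2).
\end{equation}
We estimate $I(s;(A,\tilde A)\mid\theta')$ from below and from above.

By \eqref{shear}, the pair $(A,\tilde A)$ determines numbers $p$ and $q$ with $p=V^{(k)}+O(\delta)$ and $q=sp+O(\delta^2)$. Given also $\rho$, this determines $s$ up to $O(\delta^2e^\rho)$. Indeed, if $t-\rho$ exceeds a suitable constant, then $|p|\geq e^{-\rho-2}$, and otherwise the claim follows from $0\leq s\leq\delta$. By \eqref{apart} we get $H([s]_{2t}\mid A,\tilde A)=o(t)$.

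The law of $\theta$ is invariant under $\Gamma$, so the class of $\theta'$ in $\T$ is independent of $s$. Given this class, $\theta'$ has a bounded number of possible values. Hence $H([s]_{2t}\mid\theta')\geq t-O(1)$, and
\begin{equation}\label{infolow}
I(s;(A,\tilde A)\mid\theta')\geq t-o(t).
\end{equation}

For the estimate from above, \eqref{shear} gives $H(\tilde B\mid B)=O(1)$. So
\begin{align*}
H(A,\tilde A\mid\theta')&\leq H(A\mid\theta')+H(\tilde A\mid\tilde B,\theta')+O(1)\\
&=2H(A\mid\theta')-H(B\mid\theta')+O(1).
\end{align*}
By conditional independence,
\[
H(A,\tilde A\mid\theta,s)\geq H(A\mid\theta,s)+H(\tilde A\mid\theta,s,U)\geq2H(A\mid\theta,s)-Q_k(2t).
\]
Since $(\theta',W_{2t})$ determines $Y'$ up to $O(\delta^2)$, it follows from \eqref{pinsker} that
\[
I(s;A\mid\theta')\leq I((\theta',s);W_{2t})+O(1)=I(\theta;W_{2t})+O(1)=o(t).
\]
The last three displays give
\[
I(s;(A,\tilde A)\mid\theta')\leq Q_k(2t)-H(B\mid\theta')+o(t).
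\]
Together with \eqref{infolow} this yields
\begin{equation}\label{gain}
Q_k(2t)\geq t+H(B\mid\theta,s)-o(t).
\end{equation}

Finally, $B$ determines $[\Pi_kY']_t$, and $Y'=Y+O(\delta)$. The triple $(\theta,s,W_t)$ determines $Y'$ up to $O(\delta)$, and it determines $Y'-Y=(e^{sc}-\one)Y$ up to $O(\delta^2)$. Hence, by the chain rule and \eqref{tail},
\begin{align*}
H(B\mid\theta,s)&\geq Q_k(t)+H([\Pi_{k+1}Y']_{2t}\mid\theta,s,W_t)-O(1)\\
&\geq Q_k(t)+H([\Pi_{k+1}Y]_{2t}\mid\theta,W_t)-O(1)\\
&\geq Q_k(t)+Q_{k+1}(t)-o(t).
\end{align*}
Insert this in \eqref{gain}, divide by $t$ and let $t\to\infty$. We obtain $2D_k\geq1+D_k+D_{k+1}$, as required.
\end{proof}

\subsection{The upper bound}

For $z\in[0,1)^d$ and $\theta\in\T$ put $\iota(z,\theta)=((a(z_i,\beta_i))_i,\theta)\in\Omega$.

\begin{prop}\label{upper}
Let $\cK_i\subset\cM_{\beta_i}$, $1\leq i\leq d$, be compact and convex. Suppose that the set
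\[
X=\Big\{\,x:\liminf_{L\to\infty}\ \max_i\ \dist\big(E_{\lfloor L/\ell_i\rfloor}(a(x,\beta_i)),\cK_i\big)=0\,\Big\}
\]
is not empty. Then there are random measures $\mu_i^*\in\cM_{\beta_i}$, on a common probability space, such that $\E\mu_i^*\in\cK_i$ and
\[
\dim_HX\leq\E\max\Big\{1-\sum_{i=1}^d\codim\mu_i^*,\,0\Big\}.
\]
\end{prop}

\begin{proof}
Restricting $L$ to $\tau\N$ does not change $X$. Let $n(L,\epsilon)$ be the number of values of $W_L(\iota(x\one,0))$, as $x$ ranges over the points for which the above maximum is less than $\epsilon$. Each value corresponds to an interval of length $O(e^{-L})$, and each point of $X$ lies in such an interval for infinitely many $L$. So $\limsup_LL^{-1}\log n(L,\epsilon)\geq\dim_HX$ for every $\epsilon>0$.

Choose $L_k\to\infty$ in $\tau\N$ with $\log n(L_k,1/k)\geq(\dim_HX-1/k)L_k$. Pick one such point $\iota(x\one,0)$ for each of the $n(L_k,1/k)$ values, and let $\eta_k'$ be the uniform measure on these points. Put $\eta_k=\tau^{-1}\int_0^\tau\Phi_u\eta_k'\,du$. Since $(\theta,Z)$ is constant under $\eta_k'$, concavity and \eqref{chain} give
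\[
F_{L_k}(\eta_k)\geq\log n(L_k,1/k)-O(1).
\]
Let $\lambda$ be an accumulation point of $L_k^{-1}\int_0^{L_k}\Phi_t\eta_k'\,dt$. It is invariant under the semiflow, the law of $a_i$ under $\lambda$ belongs to $\cK_i$, and $\phi(\lambda)\geq\dim_HX$ by Lemma \ref{limit}.

Let $\lambda^*$ be a random ergodic component of $\lambda$ for the semiflow, and let $\mu_i^*\in\cM_{\beta_i}$ be the law of $a_i$ under $\lambda^*$. Since $\phi$ is affine and upper semicontinuous, $\phi(\lambda)=\E\phi(\lambda^*)$. Given $\theta$, the variable $W_t$ is determined by the first $\lceil t/\ell_i\rceil$ digits of the sequences $a_i$. So
\[
h(\lambda^*)\leq\sum_ih(\mu_i^*)/\ell_i=d-\sum_i\codim\mu_i^*.
\]
By Lemma \ref{diffuse} and Proposition \ref{key}, either $\phi(\lambda^*)=0$ or $\phi(\lambda^*)\leq1-\sum_i\codim\mu_i^*$.
\end{proof}

\subsection{Almost every line}\label{almost}

In this section and the next, let $d\geq2$, $\mu_i\in\cM_{\beta_i}$, $\epsilon>0$ and
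\[
0<\gamma<1-\sum_{i=1}^d\codim\mu_i .
\]
Put $v(\theta)=e^{-\theta}$. For $\theta\in\T$ we use the representative in $\prod_i[0,\ell_i)$, so that $1/\beta_i<v_i(\theta)\leq1$. Along the points $\iota(z+uv(\theta),\theta)$, the pair $(\theta,Z)$ is constant and $Y^{(1)}$ equals $u$ plus a constant.

By Lemma \ref{words} we can choose sets $\cW_i$ of full words of length $m_i$, which are $\epsilon$-typical for $\mu_i$, begin with $0$ and differ from $0^{m_i}$, such that
\[
D:=\sum_i\frac{\log\#\cW_i}{m_i\ell_i}>d-1+\gamma .
\]
Each term of the sum is at most $1$, so $\#\cW_i\geq2$. We take $m_i$ so large that all concatenations of words from $\cW_i$ are $2\epsilon$-typical. Let
\[
K_i=\Big\{\,\sum_{j\geq0}\beta_i^{-jm_i}\pi_{\beta_i}(w_j):w_j\in\cW_i\,\Big\},\qquad K=K_1\times\dots\times K_d .
\]
Then $K_i\subset[\beta_i^{-m_i},\beta_i^{-1}]$. Since the words are full, the point in the display therefore has the expansion $w_0w_1\dots$, and there is a $\kappa_0>0$ such that
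\begin{equation}\label{inside}
\dist\big(K_i,\{\text{endpoints of cylinders of generation }n\}\big)\geq\kappa_0\beta_i^{-n}
\end{equation}
for all $i$ and $n$.

Say that a line is \emph{rich} for a bounded set $F\subset\R^d$ if there is a $\gamma'>\gamma$ such that, for all small $\delta$, the part of $F$ within distance $\delta$ of the line cannot be covered by fewer than $\delta^{-\gamma'}$ cubes of side $\delta$. This relation is preserved by affine bijections. Let $R_\theta$ be the set of $z\in[0,1)^d$ for which $z+\R v(\theta)$ is rich for $K$. This is a Borel condition on $(z,\theta)$.

The next proof uses Shmerkin's device \cite{Sh1} of splitting a self-similar measure into a part with a full-dimensional projection and a part with Fourier decay.

\begin{lem}\label{positive}
For almost every $\theta\in\Gamma$ we have $\Leb(R_\theta)>0$.
\end{lem}

\begin{proof}
Choose integers $0<q'<q$ such that $D'=Dq'/q>d-1$ and $D''=D-D'>\gamma$. Split the sum defining $K_i$ according to whether or not $j\bmod q$ lies in $[0,q')$. This gives $K=K'+K''$, where $K'$ and $K''$ are products of homogeneous self-similar sets satisfying the open set condition. Thus $\dim_HK'\geq D'$. Let $\rho''=\prod_i\rho_i''$ be the measure on $K''$ obtained by choosing the words independently and uniformly. Each $\rho_i''$ is self-similar and is not a point mass.

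Let $P_\theta$ be the orthogonal projection to $v(\theta)^\perp$. Fix any $\theta^0\in\R^d$. We claim that there is a $\kappa\in(0,\frac12)$ such that, for almost every $s\in[-1,1]$, the point $\theta=\theta^0+sc\in\R^d$ satisfies
\begin{enumerate}
\item[(a)] $\dim_HP_\theta K'=d-1$,
\item[(b)] $\widehat{\rho''}(\xi)=O_\theta(|\xi|^{-\kappa})$ for $\xi\in v(\theta)^\perp$.
\end{enumerate}

For (a), put $b_i=\prod_{j\neq i}(c_i-c_j)^{-1}$, so that $\sum_ib_ic_i^k=0$ for $0\leq k\leq d-2$. Let $g$ be a curve with $g'(s)=be^{\theta^0+sc}$. Its first $d$ derivatives are linearly independent, by the Vandermonde determinant, and the first $d-1$ of them span $v(\theta^0+sc)^\perp$. So Theorem \ref{ggw} applies.

For (b), apply Theorem \ref{kt} to each $\rho_i''$. For a small $\kappa$ and all large $R$, the set of $\xi$ with $R/2\leq|\xi|\leq R$ and $|\widehat{\rho''}(\xi)|\geq R^{-\kappa}$ is covered by $R^{1/d}$ unit cubes, each of which meets it. If the cube with centre $\xi$ meets $v(\theta^0+sc)^\perp$, then the function $\psi(s)=\langle\xi,v(\theta^0+sc)\rangle/|\xi|$ is $O(1/R)$ at $s$. By the Vandermonde determinant, $\max_{0\leq k\leq d-1}|\psi^{(k)}(s)|$ is bounded below, uniformly in $\xi$ and $s$. The derivatives of order at most $d$ are bounded above. So $[-1,1]$ splits into a bounded number of intervals, on each of which one derivative of order at most $d-1$ is bounded away from zero. The usual sublevel set estimate shows that $\{s:\psi(s)=O(1/R)\}$ has measure $O(R^{-1/(d-1)})$. Since $R^{1/d-1/(d-1)}$ is summable over $R=2^n$, the Borel--Cantelli lemma gives (b).

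The Haar measure of $\Gamma$ is invariant under translation by $\R c$, and $\theta^0$ was arbitrary. By Fubini's theorem it is therefore enough to show that (a) and (b) imply $\Leb(R_\theta)>0$.

Choose $\chi<d-1$ with $\chi>d-1-2\kappa$ and $\chi+D''>d-1+\gamma$. By (a) and Frostman's lemma there is a probability measure on $P_\theta K'$ which gives mass $O(\delta^\chi)$ to sets of diameter $\delta$. Lift it to a measure $\rho'$ on $K'$. Then $\rho'$ satisfies the same bound. The measure $P_\theta\rho'$ has finite $(d-1-2\kappa)$-energy, that is,
\[
\int_{v(\theta)^\perp}|\widehat{\rho'}(\xi)|^2|\xi|^{-2\kappa}\,d\xi<\infty .
\]
By (b), the measure $\rho=\rho'*\rho''$ on $K$ has a projection $P_\theta\rho$ with an $L^2$ density.

Given $\delta$, choose $n_i$ with $\beta_i^{-m_iqn_i}$ comparable to $\delta$. Consider the products of the cylinders given by concatenations of $qn_i$ words from $\cW_i$. These cylinders are full, so a cube of side $\delta$ meets a bounded number of the products. If $z'\in K'$, $z''\in K''$ and $z'+z''$ lies in a given product, then $z'$ lies in a given set of diameter $O(\delta)$, and $z''$ lies in a given set of $\rho''$-measure $O(\delta^{D''})$. Hence $\rho$ gives mass $O(\delta^{\chi+D''})$ to cubes of side $\delta$.

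Take a line in the direction $v(\theta)$ through a Lebesgue point of the density of $P_\theta\rho$ at which the density is positive. For small $\delta$, its $\delta$-neighbourhood has $\rho$-measure at least a constant times $\delta^{d-1}$. Since $\chi+D''-(d-1)>\gamma$, the line is rich for $K$. Such points form a set of positive measure in $v(\theta)^\perp$, and each of the lines meets the compact set $K\subset(0,1)^d$. So $\Leb(R_\theta)>0$.
\end{proof}

For a $d$-tuple $w=(w_i)$ of full words, put $g_w(z)=(\pi_{\beta_i}(w_i)+\beta_i^{-|w_i|}z_i)_i$. We call $g_w(K)$ a \emph{copy} of $K$.

\begin{lem}\label{ae}
For almost every $\theta\in\Gamma$ and almost every $z\in[0,1)^d$, every neighbourhood of $z$ contains a copy of $K$ for which $z+\R v(\theta)$ is rich.
\end{lem}

\begin{proof}
By Lemma \ref{positive} and Poincar\'e recurrence, for almost every $\theta$ there are times $t_j\to\infty$ such that $\Leb(R_{\theta^j})$ is bounded away from zero, where $\theta^j=\theta+t_j\one\in\T$. Fix such a $\theta$. Let $R^j$ be the union of the sets $g_w(R_{\theta^j})$ over all tuples $w$ of full words of lengths $n_i=n_i(t_j,\theta)$. The linear part of $g_w$ sends $v(\theta^j)$ to $e^{-t_j}v(\theta)$. So if $z\in R^j$, then $z+\R v(\theta)$ is rich for a copy of $K$ contained in a ball of radius $O(e^{-t_j})$ around $z$. It remains to show that $\limsup_jR^j$ has full measure.

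Fix $k$. The cylinders of generation $n_i-k$ in base $\beta_i$ that are shorter than $\beta_i^{-n_i}$ have total length $O(\beta_i^{-k})$. Each of the others contains a full cylinder of generation $n_i$. So for $z$ outside a set of measure $O(\sum_i\beta_i^{-k})$, the set $R^j$ fills a proportion of a ball of radius $O_k(e^{-t_j})$ around $z$ that is bounded below independently of $j$. By Fatou's lemma, this happens for infinitely many $j$ for all $z$ outside a set of measure $O(\sum_i\beta_i^{-k})$. By the Lebesgue density theorem, almost every such $z$ belongs to $\bigcup_{j\geq j_0}R^j$ for every $j_0$. Now let $k\to\infty$.
\end{proof}

\subsection{Every line}\label{every}

We call a $d$-tuple of words $\epsilon$-typical if its $i$th word is $\epsilon$-typical for $\mu_i$ for each $i$. The construction below proceeds in blocks and tolerates some bad blocks, as do those of \cite{CMS,BC}. In those papers the bad blocks occur at exceptional scales. Here they depend on the earlier choices, and Proposition \ref{key} is what controls them.

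\begin{prop}\label{segments}
For every sufficiently small $r\in(0,\frac12)$ there are $\tau>0$ and $L_0$ with the following property. Let $L\in\tau\N$ with $L\geq L_0$, let $\theta\in\Gamma$, and suppose that $x+[0,r]v(\theta)\subset[0,1)^d$. Then $[0,r]$ contains at least $e^{\gamma L}$ disjoint closed intervals of length $re^{-L}$, on each of which
\[
u\mapsto W_L\big(\iota(x+uv(\theta),\theta)\big)
\]
is constant and has a $16\epsilon$-typical value.
\end{prop}

\begin{proof}
The number $\tau$ will be admissible and large. Put $\delta=e^{-\tau}$ and $M=2\lceil\delta^{-\gamma}\rceil$. Note that $n_i(\tau,\theta)$ is $\lfloor\tau/\ell_i\rfloor$ or $\lceil\tau/\ell_i\rceil$.

\medskip\noindent\emph{Step 1: safe points and good points.} Call $p\in[0,1)^d$ \emph{safe} if the closed ball of radius $3r\delta$ around $p$ lies in one product of cylinders of generations $\lceil\tau/\ell_i\rceil$. Call it \emph{good} if, in addition, $W_\tau(\iota(p,\theta))$ is $3\epsilon$-typical for all $\theta$. We require $3r<\kappa_0/\max_i\beta_i$. Then, by \eqref{inside} and Remark \ref{concat}, any given copy of $K$ consists of good points once $\tau$ is large.

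Suppose that $z+[-\frac r8,\frac r8]v(\theta)\subset[0,1)^d$. By Lemma \ref{count}, the set of $u\in[-\frac r8,\frac r8]$ for which $z+uv(\theta)$ is not safe has measure $O((r/\delta+\tau)r\delta)$, with a constant depending only on the bases. We fix $r$ so small that this is at most $r/8$ for all large $\tau$. Since $\gamma<1$, for large $\tau$ there are then $M$ numbers $u_j\in[-\frac r8,\frac r8]$, pairwise at least $\delta$ apart, such that the points $z+u_jv(\theta)$ are safe.

Call $z\in[0,1)^d$ \emph{regular} for $\theta$ if there are $M$ numbers $u_j\in[-\frac r8,\frac r8]$, pairwise at least $\delta$ apart, such that each $z+u_jv(\theta)$ is within $r\delta/2$ of a good point. The good points form a finite union of boxes, so this is a Borel condition on $(z,\theta)$. Let $b_\tau(\theta)$ be the measure of the set of $z$ that are not regular for $\theta$.

Let $\theta$ and $z$ be as in Lemma \ref{ae}. Take a copy of $K$ that lies within $r/(16\max_i\beta_i)$ of $z$ and for which $z+\R v(\theta)$ is rich. If $\tau$ is large and $z$ is not regular, then the part of this copy within $r\delta/2$ of the line is covered by $O_r(M)$ cubes of side $r\delta/2$. For large $\tau$ this contradicts richness. By bounded convergence,
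\begin{equation}\label{few}
b_\tau(\theta)\to0\quad\text{as }\tau\to\infty,\text{ for almost every }\theta\in\Gamma .
\end{equation}

\medskip\noindent\emph{Step 2: a short list for each direction.} Fix $\theta\in\T$. Partition $\R^d$ into the \emph{tubes}
\[
Q+\big[\tfrac{kr}8,\tfrac{(k+1)r}8\big)v(\theta),\qquad k\in\Z,
\]
where $Q$ runs over a grid of cubes of side $r\delta/2$ in the hyperplane $\{z_d=0\}$. Each tube has volume comparable to $r^d\delta^{d-1}$. Two points in the same tube differ by $u_0v(\theta)+e$ with $|u_0|\leq r/8$ and $|e|\leq r\delta/2$.

Call a tube \emph{inner} if $z+[-\frac r8,\frac r8]v(\theta)\subset[0,1)^d$ for all its points $z$. In each inner tube choose a point $z$, regular if possible. By Step 1 we can choose $\delta$-separated numbers $u_1,\dots,u_M\in[-\frac r8,\frac r8]$ and safe points $p_1,\dots,p_M$ with
\[
|z+u_jv(\theta)-p_j|\leq r\delta/2,
\]
and we take all the $p_j$ good if $z$ is regular. Let $\mathcal P_\theta$ be the set of all the points $p_j$, for all inner tubes. Comparing volumes gives
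\begin{equation}\label{list}
\#\mathcal P_\theta\leq CM\delta^{1-d},\qquad
\#\{p\in\mathcal P_\theta:p\text{ is not good}\}\leq b_\tau(\theta)\,CM\delta^{1-d},
\end{equation}
where $C\geq1$ depends on $r$ and the bases, but not on $\tau$ or $\theta$.

Choose $\zeta\in(0,1)$ with $\log(2^{d+1}C)\leq\epsilon\log(1/\zeta)$. By \eqref{few} we can now fix a large admissible $\tau$ such that $\Gamma_0=\{\theta\in\Gamma:b_\tau(\theta)\leq\zeta\}$ has Haar measure at least $1-\epsilon$. Partition $\prod_i[0,\ell_i)$ into finitely many axis-parallel boxes with sides at most $\delta$. In each box choose a point $\theta^*$, belonging to $\Gamma_0$ if the box meets $\Gamma_0$. For $\theta$ in the box we have $|v(\theta)-v(\theta^*)|\leq\delta$.

\medskip\noindent\emph{Step 3: a Cantor set on each segment.} Let $\theta\in\Gamma$ and $x+[0,r]v(\theta)\subset[0,1)^d$. Since $\delta$ is small, the midpoint $x+\frac r2v(\theta)$ lies in an inner tube for $\theta^*$. Let $z$, $u_j$ and $p_j$ be the data chosen for this tube, and write
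\[
z=x+\tfrac r2v(\theta)+u_0v(\theta^*)+e,\qquad |u_0|\leq r/8,\quad|e|\leq r\delta/2 .
\]
Put $u_j'=\frac r2+u_0+u_j\in[\frac r4,\frac{3r}4]$. For $u\in[u_j',u_j'+r\delta]$ we have
\[
|x+uv(\theta)-p_j|\leq r\delta+\tfrac r4\delta+\tfrac r2\delta+\tfrac r2\delta<3r\delta .
\]
Since $p_j$ is safe, $W_\tau$ is constant on this piece of the segment, with value $W_\tau(\iota(p_j,\theta))$. So $\Phi_\tau$ maps the piece onto a new segment $x'+[0,r]v(\theta+\tau\one)\subset[0,1)^d$, and it multiplies parameter distances by $1/\delta$.

Apply the same rule to each of the $M$ new segments, and so on. At level $n$ we obtain $M^n$ closed subintervals of $[0,r]$ of length $r\delta^n$, with $\delta^n$-separated left endpoints. On each of them $W_\tau\circ\Phi_{j\tau}$ is constant for all $j<n$. Give each the mass $M^{-n}$. The resulting measure on $[0,r]$ gives mass at most $3M^{-n}$ to any interval of length $\delta^n$. Let $\eta_{x,\theta}$ be its image under $u\mapsto\iota(x+uv(\theta),\theta)$. By construction, each $\Phi_{j\tau}\eta_{x,\theta}$ is an average of measures of the same form.

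\medskip\noindent\emph{Step 4: bad blocks are rare.} Let $\mathcal B\subset\Omega$ be the set where $W_\tau$ is not $3\epsilon$-typical. We claim that there is an $N_0$ such that
\begin{equation}\label{rare}
\frac1N\sum_{j<N}\Phi_{j\tau}\eta_{x,\theta}(\mathcal B)\leq3\epsilon
\end{equation}
for all $N\geq N_0$ and all segments. Suppose not. Then there are $N_k\to\infty$ and measures $\eta_k=\eta_{x_k,\theta_k}$ whose averages $\lambda_k$, formed as in Lemma \ref{limit}, converge to an invariant measure $\lambda$ with $\lambda(\mathcal B)\geq3\epsilon$.

The measure $\lambda$ is diffuse. Indeed, for continuous $g$, the set
\[
\{\,|Y^{(1)}-g(\theta,Z)|<\delta^n/2\,\}
\]
has mass at most $3M^{-n}$ for every $\eta_{x,\theta}$, and hence for $\lambda_k$. The same bound holds for $\lambda$, since the condition is open and the laws of $(\theta,Y)$ converge. By Lusin's theorem, all Borel graphs are null sets for $\lambda$.

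Under $\eta_k$ the pair $(\theta,Z)$ is constant. Each value of $W_{N\tau}$ is taken on a parameter interval of length $O(\delta^N)$, so it has mass $O(M^{-N})$. Lemma \ref{limit} therefore gives $\tau\phi(\lambda)\geq\log M$. By subadditivity and Proposition \ref{key},
\begin{equation}\label{noloss}
H_\lambda(W_\tau\mid\theta)\geq\tau h(\lambda)\geq\log(M\delta^{1-d}).
\end{equation}
It is essential that there is no error term here.

Now consider the pair formed by the box containing $\theta$ and the value of $W_\tau$. It takes finitely many values and is continuous $\lambda$-almost everywhere. So under $\lambda$ it takes only values that it takes under some $\eta_{x,\theta}$. Each point of $\mathcal P_{\theta^*}$ accounts for at most $2^d$ values of $W_\tau$. By \eqref{list}, over each box $W_\tau$ takes at most $2^dCM\delta^{1-d}$ values. If the box meets $\Gamma_0$, then at most $\zeta\,2^dCM\delta^{1-d}$ of these values fail to be $3\epsilon$-typical. Let $\mathcal B_0$ be the part of $\mathcal B$ where the box of $\theta$ meets $\Gamma_0$. Conditioning on the box and on the event $\mathcal B_0$, we get
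\[
H_\lambda(W_\tau\mid\theta)\leq\log2+\log(2^dCM\delta^{1-d})-\lambda(\mathcal B_0)\log(1/\zeta).
\]
By \eqref{noloss} and the choice of $\zeta$, it follows that $\lambda(\mathcal B_0)\leq\epsilon$. The law of $\theta$ under $\lambda$ is supported on $\Gamma$ and invariant under $\Gamma$, so it is the Haar measure. Hence $\lambda(\mathcal B)\leq2\epsilon$. This contradiction proves \eqref{rare}.

\medskip\noindent\emph{Step 5: conclusion.} Let $L=N\tau$ with $N\geq N_0$. By \eqref{rare} and Markov's inequality, on at least $M^N/2\geq e^{\gamma L}$ of the intervals of level $N$, all but at most $6\epsilon N$ of the blocks $W_\tau\circ\Phi_{j\tau}$, $j<N$, are $3\epsilon$-typical. In each base, the other blocks make up a proportion at most $12\epsilon$ of the digits of $W_L$. Since $\tau$ is large, $W_L$ is $16\epsilon$-typical by Remark \ref{concat}.
\end{proof}

\subsection{Proofs of the theorems}

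\begin{proof}[Proof of Theorem \ref{main}]
We begin with the lower bound, and let $0<\gamma<\Delta$. We may add new bases, preserving $(*)$, with measures of codimension $0$. This can only shrink $X$, and it does not change $\Delta$. So we may assume that $\cI=\{1,2,\dots\}$ and $\cJ\neq\emptyset$. Let $(j(k))_{k\geq1}$ run through each element of $\cJ$ infinitely often. Stage $k$ of the construction uses the pairwise independent bases
\[
\mathcal F_k=\{\beta_1,\dots,\beta_k,\alpha_{j(k)}\}
\]
and the measures $\mu_1,\dots,\mu_k,\nu_{j(k)}$, whose codimensions sum to less than $1-\gamma$.

By Lemma \ref{count} there is a $B_k\geq1$ such that any interval $J\subset[0,1)$ contains at most $B_k(|J|e^t+t+1)$ endpoints of cylinders of generation $\lfloor t/\log\beta\rfloor$, $\beta\in\mathcal F_k$. Apply Proposition \ref{segments} to $\mathcal F_k$ with $16\epsilon=1/k$. Take $r=r_k\leq1/(4B_k)$ and a permitted value $L=L_k\geq k$.

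Call a closed interval \emph{$(k,t)$-adapted} if it has length $r_ke^{-t}$ and lies in one cylinder of generation $\lfloor t/\log\beta\rfloor$ for each $\beta\in\mathcal F_k$. We need two facts.
\begin{enumerate}
\item[(1)] An interval $J\subset[0,1)$ with $|J|\geq(t+1)e^{-t}$ contains a $(k,t)$-adapted interval.
\item[(2)] A $(k,t)$-adapted interval contains $\lceil e^{\gamma L_k}\rceil$ disjoint $(k,t+L_k)$-adapted intervals, on each of which the new digits in every base of $\mathcal F_k$ form a $\frac1k$-typical word.
\end{enumerate}
For (1), the endpoints cut $J$ into at most $3B_k|J|e^t$ pieces, and one of these is longer than $r_ke^{-t}$. For (2), the map
\[
x\mapsto\big(f_\beta^{\lfloor t/\log\beta\rfloor}(x)\big)_{\beta\in\mathcal F_k}
\]
sends the interval affinely onto a segment $z+[0,r_k]v(\theta)$, where $\theta\in\Gamma$ is the class of $t\one$. So Proposition \ref{segments} applies.

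Start with $t_1=0$ and the interval $[0,r_1]$. In stage $k$ we apply (2) $N_k$ times in succession, and reach the time $t_k'=t_k+N_kL_k$. We then put $t_{k+1}=t_k'+\sqrt{t_k'}$ and use (1) to replace each interval by one $(k+1,t_{k+1})$-adapted subinterval. Here $N_k$ is taken so large that
\[
r_ke^{\sqrt{t_k'}}\geq t_{k+1}+1,\qquad t_k+L_{k+1}+\log(1/r_{k+1})\leq t_k'/k .
\]
The first inequality allows the use of (1). Let $X'$ be the resulting Cantor set.

By the second inequality, the ratio of the times of consecutive levels tends to $1$, and the transition periods $[t_k',t_{k+1}]$ have density zero. The level at time $t$ consists of at least $e^{\gamma t-o(t)}$ disjoint intervals of a common length $e^{-t-o(t)}$, all with the same number of children. Distribute mass equally among the intervals of each level. An interval whose length $u$ lies between the lengths at two consecutive levels meets a bounded number of intervals of the coarser level, so it has mass at most $u^{\gamma-o(1)}$. Hence $\dim_HX'\geq\gamma$.

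Let $x\in X'$ and fix $i$. Apart from a set of positions of density zero, $a(x,\beta_i)$ is made up of the words from (2). Their lengths tend to infinity but are negligible compared with their positions, and those from stage $k$ are $\frac1k$-typical for $\mu_i$. By Remark \ref{concat}, $x\in G^{\beta_i}_{\mu_i}$. Next fix $j$ and let $k\to\infty$ with $j(k)=j$. All but a proportion $o(1)$ of the first $\lfloor t_k'/\log\alpha_j\rfloor$ digits in base $\alpha_j$ come from stage $k$. So $\nu_j\in A^{\alpha_j}(x)$. Thus $X'\subset X$, and $\dim_HX\geq\Delta$.

For the upper bound, let the measures be ergodic and assume that $X\neq\emptyset$. Apply Proposition \ref{upper} to finitely many of the $\beta_i$ and at most one $\alpha_j$, each compact convex set consisting of the given measure alone. The set in that proposition contains $X$. Ergodic measures are extreme points, so the random measures are almost surely equal to the given ones. Taking the infimum over all such finite families gives $\dim_HX\leq\max\{\Delta,0\}$.
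\end{proof}

\begin{proof}[Proof of Theorem \ref{vectors}]
For a frequency vector $\bar p$, let $\cK(\bar p)$ be the compact convex set of invariant measures that give it. Entropy is upper semicontinuous, so $\cK(\bar p)$ contains a measure of codimension $\codim\bar p$. Theorem \ref{main}, applied to such measures, gives the lower bound
\begin{equation}\label{vectorbound}
1-\sum_i\codim\bar p_i-\sup_j\codim\bar q_j .
\end{equation}
For one base, Proposition \ref{upper} gives the matching upper bound $1-\E\codim\mu^*=1-\codim\E\mu^*\leq1-\codim\bar p$. This proves \eqref{onebase}, and hence the stated inequality. If $\cI$ is empty, the reverse inequality is trivial.

Now let the base be an integer $b$. For a measure $\mu\in\cM_b$ with $\mu[w]=0$ whenever $p_w=0$, put
\[
\psi_{\bar p}(\mu)=\sum_{w:\,p_w>0}\mu[w]\log_b\big(b\,p(w)\big).
\]
Clearly $\psi_{\bar p}(\mu)\leq\codim_\infty\bar p$. The entropy $h(\mu)$ is at most the conditional entropy of the $m$th digit given the preceding ones, and this is at most $-\sum_w\mu[w]\log p(w)$. So $\psi_{\bar p}(\mu)\leq\codim\mu$, with equality for the Markov measure determined by $\bar p$. The affine function $\psi_{\bar p}$ is constant on $\cK(\bar p)$, and its value there is therefore $\codim\bar p$. In particular $\codim_\infty\bar p\geq0$.

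Take finitely many of the $\bar p_i$ and at most one $\bar q_j$, and relabel them $\bar p_1,\dots,\bar p_d$. Apply Proposition \ref{upper} with $\cK_i=\cK(\bar p_i)$. Almost surely, $\mu_i^*$ gives zero mass to the words of frequency zero in $\bar p_i$. By hypothesis $\sum_i\psi_{\bar p_i}(\mu_i^*)\leq1$. Hence
\[
\E\max\Big\{1-\sum_i\codim\mu_i^*,\,0\Big\}\leq\E\Big(1-\sum_i\psi_{\bar p_i}(\mu_i^*)\Big)=1-\sum_i\codim\bar p_i .
\]
The infimum over the finite families is \eqref{vectorbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonconv}]
The upper bound is contained in Theorem \ref{main}. For the lower bound, let $\nu_j\in\cM_{\alpha_j}$ have codimension $0$ and give positive mass to every word of $S_{\alpha_j}$. Let $0<t<1$. The measure $\nu_j'=(1-t)\nu_j+t\delta_{0^\infty}$ has codimension $t$. It differs from $\nu_j$ on every non-empty word $w$ of $S_{\alpha_j}$, because $0<\nu_j[w]<1$. So if both measures lie in $A^{\alpha_j}(x)$, then no such word has a limiting frequency. Apply Theorem \ref{main} with each $\alpha_j$ listed twice, once for each measure, and let $t\to0$.
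\end{proof}

\begin{proof}[Proof of Theorem \ref{integers}]
After adding a base with its uniform measure, we may assume that $d\geq2$. Apply Proposition \ref{segments} with a slightly larger exponent $\gamma'$ in place of $\gamma$, and with $\epsilon/32$ in place of $\epsilon$. Define $t<0$ by $re^{-t}=N$, put $n_i=\lfloor t/\ell_i\rfloor$, and let $\theta\in\Gamma$ be the class of $t\one$. The map
\[
y\mapsto(b_i^{n_i}y)_i=e^ty\,v(\theta)
\]
sends $[N,2N]$ onto $rv(\theta)+[0,r]v(\theta)\subset[0,1)^d$. Let $L$ be the largest multiple of $\tau$ not exceeding $\log N$. For large $N$, the proposition gives at least $e^{\gamma'L}\geq N^\gamma$ disjoint closed subintervals of $[N,2N]$ of length $Ne^{-L}\geq1$. Each contains an integer. The digit string of this integer in base $b_i$ differs from the $i$th word of $W_L$ only by a bounded number of digits at each end. That word is $\epsilon/2$-typical, so the string is $\epsilon$-typical for large $N$.
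\end{proof}

\begin{proof}[Proof of Corollary \ref{graham}]
For (a), apply Theorem \ref{integers}, with a sufficiently small tolerance, to the uniform Bernoulli measures on the sets $D_i$. Their codimensions are $\log_{b_i}(b_i/\#D_i)$.

For (b), use the same measures for the bases $p=3,5,7$ and the sets $D_p=\{0,\dots,(p-1)/2\}$, with a tolerance $\epsilon'$. This is allowed with $\gamma=0.025$, because
\[
\log_32+\log_53+\log_74-2=0.0259\ldots .
\]
By Kummer's theorem, the exponent of $p$ in $\binom{2n}n$ is the number of carries when $n$ is added to itself in base $p$. Fix $k$. Suppose that there is a carry out of some position other than the $k$ lowest. Among the digit in that position and the next $k-1$ lower digits, either one lies outside $D_p$, or all are equal to $(p-1)/2$. The words of length $k$ with this property have total measure $(\#D_p)^{-k}\leq2^{-k}$. So for the integers given by Theorem \ref{integers}, the number of carries is at most
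\[
\big(2^{-k}+O_k(\epsilon')\big)(\log_pn+1)+k .
\]
Choose first $k$ large and then $\epsilon'$ small. For large $N$, the power of each of the three primes in $\binom{2n}n$ is then at most $n^{\epsilon/3}$.
\end{proof}

\end{document}
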